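\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\G}{\mathbb G}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Sc}{\mathcal S}
\newcommand{\T}{\mathcal T}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\begin{document}

\title[Differentiability without PI pieces]
{Differentiability of $\ell_1$-valued maps on spaces without PI pieces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that almost everywhere differentiability of $\ell_1$-valued Lipschitz maps does not imply PI rectifiability. This settles the case of $\ell_1$, which goes back to Schioppa, in the problem of Bate and Wald of finding the Banach spaces $Y$ that admit a purely PI unrectifiable $Y$-Lipschitz differentiability space. We solve this problem for every Banach lattice with the Radon--Nikodym property: such a space exists exactly when $Y$ has finite cotype.

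The examples come from adding vertical shortcuts to Heisenberg groups of dimension at least five. The same construction turns a ball in any non-abelian Carnot group into a purely PI unrectifiable Lipschitz differentiability space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Che} Cheeger extended Rademacher's theorem to \emph{PI spaces}, that is, to complete doubling metric measure spaces with a Poincar\'e inequality. Cheeger and Kleiner \cite{CK09} proved that the conclusion persists for Lipschitz maps into any Banach space with the Radon--Nikodym property (RNP). A space on which all Lipschitz maps into a given Banach space $Y$ are differentiable almost everywhere is called a \emph{$Y$-Lipschitz differentiability space}, or $Y$-LDS. Precise definitions are in Section~\ref{sec:prel}.

It is natural to ask whether the Poincar\'e inequality is necessary. The answer depends on the target. By the work of Bate and Li \cite{BL} and of Eriksson-Bique \cite{EB}, a space that is a $Y$-LDS for \emph{every} $Y$ with the RNP is \emph{PI rectifiable}: up to a null set, it is a countable union of pieces of PI spaces. On the other hand, Schioppa \cite{Sch} constructed an $\ell_2$-LDS that is \emph{purely PI unrectifiable}, meaning that it has no such piece at all.

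Bate and Wald \cite[Section 1]{BW} asked for which Banach spaces $Y$ there is a purely PI unrectifiable $Y$-LDS. Starting from Laakso spaces, they found examples for all superreflexive $Y$. They also proved that their examples fail for every non-superreflexive $Y$. In particular, the case of $\ell_1$ remained open; see \cite[(Q2)]{Sch} and the discussion after the main theorem of \cite{BW}. We show that superreflexivity is not the dividing line.

\begin{theorem}\label{thm:l1}
There is a compact Ahlfors $6$-regular $\ell_1$-LDS that is purely PI unrectifiable.
\end{theorem}

For Banach lattices we can answer the question completely.

\begin{theorem}\label{thm:lattice}
Let $Y$ be a Banach lattice with the RNP. There is a purely PI unrectifiable $Y$-LDS if and only if $Y$ has finite cotype.
\end{theorem}

The RNP is no real restriction here, since without it almost every point of a $Y$-LDS is isolated \cite[Section 2.2]{BW}.

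Our examples rest on the shortening technique of Le Donne, Li and Rajala \cite{LLR}. They observed that in the Heisenberg group one can bring two vertically aligned points close together without changing distances far from them, and that this can be done at infinitely many scales at once. We apply their technique along a rapidly decreasing sequence of scales, and obtain the following.

\begin{theorem}\label{thm:main}
Let $\G$ be a non-abelian Carnot group of homogeneous dimension $Q$, let $X$ be the closed unit ball of its Carnot--Carath\'eodory distance $d_{cc}$, and let $\mu$ be a Haar measure. There is a distance $d$ on $X$ such that
\begin{enumerate}
\item the identity $(X,d_{cc})\to(X,d)$ is a Lipschitz homeomorphism;
\item $(X,d,\mu)$ is Ahlfors $Q$-regular;
\item $(X,d,\mu)$ is purely PI unrectifiable;
\item $(X,d,\mu)$ is a $Y$-LDS whenever $Y$ is $q$-uniformly convex with $2\le q<Q$;
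\item if $\G$ is the Heisenberg group $\Hb^m$ of dimension $2m+1\ge5$, then $(X,d,\mu)$ is a $Y$-LDS whenever $Y$ has the RNP and is isomorphic to a subspace of a $q$-concave Banach lattice with $q<m+1$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:l1} is the case $m=2$. That one space works for $\ell_1$ and for all other subspaces of $L_1$ with the RNP. Bate and Wald also asked whether the differentiability of Lipschitz functions can survive shortcuts in Carnot groups \cite[Section 1.1]{BW}. Since $Q\ge4$, item (4) shows that it does in every non-abelian Carnot group, provided that the scales of the shortcuts decrease fast enough.

The remaining implication of Theorem~\ref{thm:lattice} does not use the lattice structure.

\begin{theorem}\label{thm:cotype}
If a Banach space $Y$ does not have finite cotype, then every $Y$-LDS is PI rectifiable.
\end{theorem}

Let us relate the proofs to earlier work. The idea that differentiability survives when Lipschitz maps nearly identify the two ends of most shortcuts is due to Schioppa \cite{Sch} and to Bate and Wald \cite{BW}. That $L_1$-valued maps collapse the center of the Heisenberg group was discovered by Cheeger and Kleiner \cite{CK10}. The collapse was quantified in \cite{CKN} and, sharply in dimensions five and higher, by Naor and Young \cite{NY}. For uniformly convex targets see \cite{ANT,LaN}.

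Those estimates are averages over the whole group. Shortcuts occupy a small part of the group, and we need to control the map at those particular places. Specifically, we need the vertical increments at the shortcuts to be summable to the power $Q$. We prove this by a short martingale argument that uses neither cut metrics nor the structure of sets of finite perimeter. In a lattice, an increment of the martingale of horizontal gradients is paid for by a gain in norm, except in one horizontal direction per coordinate. When $m\ge2$, the hyperplane orthogonal to that direction still generates the center, a feature of higher Heisenberg groups that is also important in \cite{NY}.

We do not decide the question for general spaces of finite cotype, such as the trace class, nor whether the first Heisenberg group can be used in Theorem~\ref{thm:l1}.

Items (1)--(3) of Theorem~\ref{thm:main} are proved in Section~\ref{sec:short}, and items (4) and (5) in Section~\ref{sec:sum}. Theorems~\ref{thm:cotype} and~\ref{thm:lattice} are proved in Section~\ref{sec:cotype}.

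\section{Preliminaries}\label{sec:prel}

Metric measure spaces $(X,d,\mu)$ are complete and separable, and $\mu$ is a nonzero locally finite Borel measure. Banach spaces are real and nonzero. For a map $f$ into a Banach space we write
\[
 \Lip(f;x)=\limsup_{y\to x}\frac{\norm{f(y)-f(x)}}{d(x,y)},
\]
with the value $0$ at isolated points.

\begin{definition}[$Y$-LDS]
The space $(X,d,\mu)$ is a \emph{$Y$-LDS} if almost all of it is covered by countably many Borel sets $U$, each equipped with a Lipschitz map $\varphi\colon X\to\R^n$, with the following property. For every Lipschitz $f\colon X\to Y$ and almost every $x\in U$ there is a unique linear $D\colon\R^n\to Y$ with $\Lip(f-D\circ\varphi;x)=0$. The pairs $(U,\varphi)$ are called \emph{charts}.
\end{definition}

\begin{definition}[PI piece]
A Borel set $U\subseteq X$ of positive measure is a \emph{PI piece} if there is a biLipschitz embedding $\iota$ of $U$ into a PI space $(M,\nu)$ with $\iota_\#(\mu|_U)\ll\nu$. The space $X$ is \emph{PI rectifiable} if countably many PI pieces cover almost all of it, and \emph{purely PI unrectifiable} if it has no PI piece.
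\end{definition}

A Banach space is \emph{$q$-uniformly convex} if its modulus of convexity is at least $c\varepsilon^q$ for some $c>0$. A Banach lattice is \emph{$q$-concave} if there is $C$ such that
\[
 \Big(\sum_i\norm{a_i}^q\Big)^{1/q}\le C\,\Big\Vert\Big(\sum_i|a_i|^q\Big)^{1/q}\Big\Vert
\]
for all finite families $(a_i)$. We use the following facts from \cite[Sections 1.b, 1.d and 1.f]{LT}. A lattice of finite cotype is $q$-concave for some $q<\infty$. A $q$-concave lattice is concave for all larger exponents, and has an equivalent lattice norm for which $C=1$. If it is separable, it can be represented as an ideal in $L_1(\Sigma)$ for a probability space $\Sigma$, with pointwise lattice operations.

\subsection{Carnot groups and their distances}

Let $\G$ be a Carnot group of step $s\ge2$. We identify it with its Lie algebra $V_1\oplus\dots\oplus V_s$ and fix a Euclidean norm on each layer. We write $\delta_r$ for the dilations, $\mu$ for the Lebesgue measure, $h=\dim V_1$, and $\pi\colon\G\to V_1=\R^h$ for the projection. For $\Hb^m$ we have $h=2m$ and $Q=2m+2$, and we use the standard norms, so that the unitary group $U(m)$ acts by automorphisms preserving them. Constants $c,C>0$ depend only on $\G$ and, where relevant, on $q$ and $Y$.

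The next lemma is a form of the observation behind \cite[Section 4.1]{LLR}. For general Carnot groups see also \cite{BW}.

\begin{lemma}\label{lem:norm}
There are $\varepsilon_1=1$ and $\varepsilon_2,\dots,\varepsilon_s>0$ such that $N(x)=\max_j(\varepsilon_j|x_j|)^{1/j}$ satisfies
\begin{equation}\label{eq:excess}
 N(xzy)\le N(x)+N(y)
\end{equation}
for all $x,y\in\G$ and all $z\in V_s$ with $N(z)\le\min(N(x),N(y))$.
\end{lemma}

\begin{proof}
Put $a=N(x)$ and $b=N(y)$. We have $(xy)_j=x_j+y_j+P_j(x,y)$, where $P_1=0$ and $P_j$ is a homogeneous polynomial of degree $j$ in the lower layers, each monomial of which involves both $x$ and $y$. Once $\varepsilon_1,\dots,\varepsilon_{j-1}$ are fixed, we can therefore choose $\varepsilon_j$ so that $\varepsilon_j|P_j(x,y)|\le\sum_{i=1}^{j-1}a^ib^{j-i}$. As $\binom ji\ge2$ for $0<i<j$,
\[
 \varepsilon_j|(xy)_j|\le(a+b)^j-\sum_{i=1}^{j-1}a^ib^{j-i}.
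\]
Inserting $z$ only adds $z$ to the last layer, and $\varepsilon_s|z|=N(z)^s\le ab^{s-1}$.
\end{proof}

Taking $z=0$ shows that $\rho(x,y)=N(x^{-1}y)$ is a left-invariant homogeneous distance. It is biLipschitz equivalent to $d_{cc}$. We denote its closed balls by $B(x,r)$. We fix $z\in V_s$ with $N(z)=1$.

We will use Pansu's theorem \cite{Pan} for targets with the RNP \cite{CK09,MR}. If $Y$ has the RNP and $f$ is a $Y$-valued Lipschitz map on an open subset of $\G$, then for almost every $x$ there is $\nabla f(x)\in Y^h$ such that
\begin{equation}\label{eq:pansu}
 f(y)=f(x)+\langle\nabla f(x),\pi(y)-\pi(x)\rangle+o(\rho(x,y)).
\end{equation}
Here $\langle G,v\rangle=\sum_iv_iG_i$. If $f$ is $1$-Lipschitz for $\rho$, each component of $\nabla f$ has norm at most $1$.

\subsection{Vertical increments and horizontal gradients}

Call a subspace $H\subseteq V_1$ \emph{admissible} if $H=V_1$, or if $\G=\Hb^m$ with $m\ge2$ and $H$ is a hyperplane. The subgroup $W$ generated by $H$ is then a Carnot group containing $V_s$. Indeed, a hyperplane of $\R^{2m}$ contains two vectors with nonzero bracket when $m\ge2$. The homogeneous dimension $\kappa$ of $W$ is $Q$ in the first case and $Q-1$ in the second.

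Fix a continuous probability density $\phi$ supported in $B(0,1)$, and put $\phi_t=t^{-Q}\phi\circ\delta_{1/t}$. We write $q'=q/(q-1)$.

\begin{lemma}\label{lem:kernel}
There is $A_0\ge2$ such that for every admissible $H$ and all $0<t\le r$ there is a continuous map $K=K_{H,t,r}\colon\G\to H$ with the following properties.
\begin{enumerate}
\item If $Y$ has the RNP and $f\colon B(0,A_0r)\to Y$ is Lipschitz, then
\[
 \int\big(f(x\,\delta_rz)-f(x)\big)\phi_t(x)\,dx=\int\langle\nabla f,K\rangle\,d\mu .
\]
\item We have $|K|\le K^*$, where $K^*$ depends only on $\kappa,t,r$, vanishes outside $B(0,A_0r)$, and satisfies
\[
 \norm{K^*}_{L_{q'}}\le Ct^{1-Q/q}\qquad\text{for }1<q<\frac{Q}{Q-\kappa+1}.
\]
\item For fixed $0<t_0\le r$, the maps $K_{H,t,r}$ with $t_0\le t\le r$ and $H$ admissible are equicontinuous.
\end{enumerate}
\end{lemma}

\begin{proof}
Every $a\in W$ is a product $v_1\cdots v_k$ with $v_i\in H$, $k\le C$ and $|v_i|\le CN(a)$ \cite[Lemma 1.40]{FS}. The $v_i$ can be chosen as Borel functions of $a$. All hyperplanes are equivalent under $U(m)$, so the constants here and below do not depend on $H$.

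For a continuous compactly supported density $\sigma$, put $\sigma^a(y)=\sigma(ya^{-1})$. Integrating $\nabla f$ along the $k$ horizontal segments and using Fubini's theorem, we get
\begin{equation}\label{eq:move}
 \int f\,(\sigma^a-\sigma)\,d\mu=\int\langle\nabla f,K_{\sigma,a}\rangle\,d\mu,
 \quad
 K_{\sigma,a}=\sum_{i=1}^kv_i\int_0^1\sigma^{v_1\cdots v_{i-1}(\tau v_i)}\,d\tau .
\end{equation}
The map $K_{\sigma,a}$ takes values in $H$, is bounded by $CN(a)\sup\sigma$, and is supported within distance $CN(a)$ of the support of $\sigma$.

Let $J\ge0$ be the least integer with $2^Jt\ge r$. Let $\nu_j$ be the Haar measure of $W$, restricted to $B(0,2^jt)$ and normalized to have mass one. Define
\[
 \sigma_0=\phi_t,\qquad \sigma_j=\int\sigma_{j-1}^a\,d\nu_j(a)\quad(1\le j\le J).
\]
Then $\sigma_j$ is supported in $B(0,2^{j+1}t)$. Since $W$ is unimodular,
\[
 \int_W\sigma_j(yw)\,dw=\int_W\phi_t(yw)\,dw\le Ct^{\kappa-Q}.
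\]
The inequality holds because the $w\in W$ with $N(yw)\le t$ form a set of diameter at most $2t$. As $\nu_j$ has density at most $C(2^jt)^{-\kappa}$ on $W$, it follows that
\[
 \sup\sigma_j\le Ct^{\kappa-Q}(2^jt)^{-\kappa}\qquad(0\le j\le J).
\]

Put $L=\sum_{j=1}^J\int K_{\sigma_{j-1},a}\,d\nu_j(a)$. By \eqref{eq:move},
\[
 \int f\,(\sigma_J-\phi_t)\,d\mu=\int\langle\nabla f,L\rangle\,d\mu .
\]
The $j$th term of $L$ is supported in $B(0,C2^jt)$ and is bounded by $Ct^{\kappa-Q}(2^jt)^{1-\kappa}$. Hence $|L(x)|\le Ct^{\kappa-Q}(t+N(x))^{1-\kappa}$.

Write $\zeta=\delta_rz$. Since $\zeta$ is central, the gradient of $x\mapsto f(x\zeta)$ is $\nabla f(x\zeta)$. Applying the last identity to both $f$ and this translate, we see that (1) holds for
\[
 K(x)=L(x)-L(x\zeta^{-1})+K_{\sigma_J,\zeta}(x),
\]
provided that $A_0$ is large enough for $B(0,A_0r)$ to contain all the segments used. On that ball $|K|$ is bounded by
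\[
 K^*(x)=Ct^{\kappa-Q}\Big((t+N(x))^{1-\kappa}+(t+N(x\zeta^{-1}))^{1-\kappa}\Big).
\]
The condition on $q$ says that $(\kappa-1)q'>Q$. Thus
\[
 \norm{K^*}_{L_{q'}}\le Ct^{\kappa-Q}\,t^{1-\kappa+Q/q'}=Ct^{1-Q/q},
\]
which is (2). Finally, $K$ is a sum of at most $C(J+1)$ averages of maps $v\,\phi_t^a$ with $|v|,N(a)\le Cr$. This gives (3).
\end{proof}

\subsection{Shortening distances}

We follow the terminology of \cite{LLR}. Let $\T$ be a family of two-point subsets of a metric space $(X,\rho)$, called \emph{shortcuts}, each with a positive \emph{cost}. An \emph{itinerary} from $x$ to $y$ is a sequence
\[
 x=b_0,\ a_1,\ b_1,\ \dots,\ a_k,\ b_k,\ a_{k+1}=y,\qquad \{a_i,b_i\}\in\T,\quad k\ge0 .
\]
Its steps $(b_{i-1},a_i)$ are \emph{walks} and are charged their $\rho$-length. Its steps $(a_i,b_i)$ are \emph{flights} and are charged the cost of the shortcut. The infimum of the total charge defines a semi-distance $d_\T\le\rho$. A map that is $L$-Lipschitz with respect to the charge of each single walk and each single flight is $L$-Lipschitz for $d_\T$.

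\section{Destroying PI pieces using shortcuts}\label{sec:short}

In this section we construct the distance of Theorem~\ref{thm:main}, prove items (1)--(3), and reduce items (4) and (5) to a summability estimate.

Let $X$ be the closed unit ball of $d_{cc}$. Its boundary is null by homogeneity. Moving along geodesics towards the origin shows that $(X,\rho,\mu)$ is Ahlfors $Q$-regular.

\subsection{Constructing the shortcuts}

Put $A=A_0+11$, $\alpha_n=n^{-1/Q}$ and $r_0=1$. We define by induction partitions $\Pc_n$, radii $r_n$ and finite sets $\Nc_n\subset X$. Each $\Pc_n$ consists of the non-null intersections with $X$ of the Euclidean dyadic cubes of one generation. We call these sets \emph{cells}. Take any such partition as $\Pc_1$.

Suppose that $\Pc_n$ and the shortcuts of levels less than $n$ have been chosen. In the interior of each $I\in\Pc_n$ take a compact set $I'$ with $\mu(I')\ge\mu(I)/2$ that contains no endpoint of an earlier shortcut. Choose $r_n\le r_{n-1}/10$ so small that, for every $I$ and every $p\in I'$, the ball
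\[
 B_p=B(p,Ar_n)
\]
lies in the interior of $I$ and contains no such endpoint. In each $I'$ choose a maximal set of points with mutual distances greater than $2Ar_n$, and let $\Nc_n$ be the union of these sets. The balls $B_p$ with $p\in\Nc_n$ are then pairwise disjoint, and each cell $I$ contains at least $c\mu(I)r_n^{-Q}$ of them.

Put $z_n=\delta_{r_n}z$ and $c_n=\alpha_nr_n$. The \emph{shortcuts of level $n$} are the pairs
\[
 \{p,p'\},\qquad p\in\Nc_n,\quad p'=pz_n,
\]
each with cost $c_n$. Note that $\rho(p,p')=r_n$.

Finally, choose a refinement $\Pc_{n+1}$ of $\Pc_n$ so fine that the following two conditions hold.
\begin{enumerate}
\item[(a)] The union $E_n$ of the cells of $\Pc_{n+1}$ contained in $\bigcup_{p\in\Nc_n}B(p,c_n/4)$ satisfies
\[
 \mu(E_n\cap I)\ge c\,\alpha_n^Q\mu(I)\qquad\text{for all }I\in\Pc_n .
\]
\item[(b)] For every $w\in X$, every admissible $H$ and every $t\in[2^{-n}r_n,r_n]$, the oscillation of $x\mapsto K_{H,t,r_n}(w^{-1}x)$ on each cell of $\Pc_{n+1}$ is at most
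\[
 \frac{2^{-n}r_n}{2h\,\mu(X)} .
\]
\end{enumerate}
Condition (a) can be met because dyadic cubes exhaust open sets. Condition (b) can be met by Lemma~\ref{lem:kernel}(3).

Let $\Sc$ be the family of all these shortcuts and let $d=d_\Sc$. By construction, if $a$ and $b$ are endpoints of distinct shortcuts and $n$ is the larger of their levels, then
\begin{equation}\label{eq:sep}
 \rho(a,b)\ge(A-1)r_n\ge10r_n .
\end{equation}

\subsection{Properties of the new distance}

The next lemma says that at most one shortcut matters at a given location and scale. Its proof is the reduction of itineraries from \cite[Section 3.2]{LLR}.

\begin{lemma}\label{lem:one}
Let $\T\subseteq\Sc$, $x,y\in X$ and $t>d_\T(x,y)$. Either $\rho(x,y)\le5t$, or there is $\{a,b\}\in\T$, of some level $n$, such that
\[
 c_n<t<r_n,\qquad\rho(x,a)\le5t,\qquad\rho(b,y)\le5t .
\]
\end{lemma}

\begin{proof}
Among the itineraries from $x$ to $y$ with total charge less than $t$, choose one with the fewest flights. It uses no shortcut twice, since otherwise we could delete a loop containing a flight.

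Suppose that some flight, of level $n$, has both a preceding and a following flight of level at most $n$. By \eqref{eq:sep}, its two adjacent walks have length at least $r_n$. By \eqref{eq:excess}, these three steps can be replaced with a single walk at no extra charge. This contradicts minimality. So no interior term in the sequence of levels is at least as large as both of its neighbors.

It follows that each level occurs at most twice. Indeed, if a level occurred three times, the largest level from the first to the third occurrence would be attained strictly between them, and this would give such a term.

Call a flight of level $n$ \emph{long} if $r_n>t$. The other flights have total $\rho$-length at most $2\sum_{r_n\le t}r_n\le4t$, and the walks have total length less than $t$. Two successive long flights would thus have endpoints within distance $5t$, contrary to \eqref{eq:sep}. So there is at most one long flight, and the lemma follows.
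\end{proof}

\begin{proposition}
Items (1) and (2) of Theorem~\ref{thm:main} hold.
\end{proposition}

\begin{proof}
Suppose that $d(x,y)=0$ and $x\ne y$. The second alternative of Lemma~\ref{lem:one} holds for all small $t$. As $t\to0$, the inequality $c_n<t$ forces $n\to\infty$. Then $\rho(x,y)\le10t+r_n\to0$, a contradiction. So $d$ is a distance. Since $d\le\rho$ and $(X,\rho)$ is compact, item (1) follows.

The open $d$-ball of center $x$ and radius $t$ contains $X\cap B(x,t/2)$. By \eqref{eq:sep}, at most one shortcut with $r_n>t$ has an endpoint in $B(x,5t)$. Hence, by Lemma~\ref{lem:one}, the $d$-ball is covered by three $\rho$-balls of radius $5t$. This proves item (2).
\end{proof}

\subsection{No PI pieces}

We construct one map into a space with the RNP that is not differentiable on any set of positive measure. The use of an $\ell_1$-sum of finite-dimensional spaces as the target comes from \cite{BL}.

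For $p\in\Nc_n$ let $d_p$ be the distance defined by all shortcuts except $\{p,p'\}$. We claim that
\begin{equation}\label{eq:dp}
 d_p(p,p')\ge r_n/10 .
\end{equation}
If not, apply Lemma~\ref{lem:one} with $t=r_n/10$. The first alternative is false. The second gives another shortcut, of level at most $n$, with an endpoint within $r_n/2$ of $p$. This contradicts \eqref{eq:sep}.

Choose $n_1<n_2<\cdots$ so that $\alpha_n\le2^{-j}/10$ for $n\ge n_j$. Let $\Lambda_j$ be the union of the sets $\Nc_n$ with $n_j\le n<n_{j+1}$. For $p\in\Lambda_j\cap\Nc_n$ put
\[
 u_p(x)=\max\{0,\ c_n-2^{-j}d_p(x,p)\}.
\]
Then $u_p(p)=c_n$, and $u_p(p')=0$ by \eqref{eq:dp}. Define
\[
 F\colon X\to Z=\Big(\bigoplus_j\ell_\infty(\Lambda_j)\Big)_{\ell_1},
 \qquad F=\big((u_p)_{p\in\Lambda_j}\big)_{j\in\N}.
\]
The space $Z$ has the RNP, since each $\Lambda_j$ is finite. On a walk or a flight, a function $u_p$ with $p\in\Lambda_j$ changes by at most $2^{-j}$ times the charge. The only exception is the flight $\{p,p'\}$, on which it changes by exactly the charge. Therefore $F$ is $2$-Lipschitz for $d$.

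\begin{proposition}
Item (3) of Theorem~\ref{thm:main} holds.
\end{proposition}

\begin{proof}
Each $E_n$ is a union of cells of $\Pc_{n+1}$. So condition (a) gives
\[
 \mu\Big(X\setminus\bigcup_{n\ge k}E_n\Big)\le\mu(X)\prod_{n\ge k}(1-c\alpha_n^Q)=0
\]
for every $k$. Thus almost every point lies in infinitely many $E_n$.

Let $U\subseteq X$ be a Borel set of positive measure. Almost every $x\in U$ is a density point of $U$ in the regular space $(X,d,\mu)$ and lies in infinitely many $E_n$. Fix such an $x$. For infinitely many $n$ there is $p\in\Nc_n$ with $x\in B(p,c_n/4)$. The ball $B(p',c_n/4)$ has measure comparable to $c_n^Q$, and it lies in the $d$-ball of center $x$ and radius $2c_n$. For large $n$ it therefore contains a point $y_n\in U$. We have
\[
 d(x,y_n)\le\tfrac32c_n,\qquad u_p(x)-u_p(y_n)\ge\tfrac34c_n .
\]
So the vector $(F(y_n)-F(x))/d(x,y_n)$ has norm at least $1/2$ in the summand of $Z$ that corresponds to the level $n$. The index of this summand tends to infinity with $n$. Hence these vectors have no convergent subsequence.

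Suppose now that $\iota\colon U\to M$ exhibits $U$ as a PI piece. Lipschitz maps from a doubling subset into a Banach space admit Lipschitz extensions \cite{LeN}, so we may extend $F\circ\iota^{-1}$ to $M$. By \cite{CK09}, the extension is differentiable at $\iota(x)$ for $\mu$-almost every $x\in U$. At such a point the difference quotients are bounded and approach a finite-dimensional subspace. They thus have a convergent subsequence, which is a contradiction.
\end{proof}

\subsection{Differentiability across the shortcuts}

Let $Y$ have the RNP and let $f\colon(X,d)\to Y$ be Lipschitz. Then $f$ is also Lipschitz for $\rho$. For $p\in\Nc_n$ define the \emph{vertical increment}
\[
 \beta_p=\max_{w\in B(p,5r_n)}\norm{f(wz_n)-f(w)} .
\]

\begin{proposition}\label{prop:crit}
If $\sum_n\sum_{p\in\Nc_n}\beta_p^Q<\infty$, then at almost every point $f$ has a unique differential with respect to the distance $d$ and the chart $\pi$.
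\end{proposition}

\begin{proof}
Flights do not change $\pi$, so $\pi$ is $1$-Lipschitz for $d$. Uniqueness follows by moving along horizontal lines, since $d\le\rho$.

For each $k\in\N$, the sets $B(p,k\beta_p)\cup B(p',k\beta_p)$ have summable measures. By the Borel--Cantelli lemma, almost every $x$ has the following property: for every $k$,
\begin{equation}\label{eq:bc}
 \beta_p\le\tfrac1k\min\{\rho(x,p),\rho(x,p')\}\quad\text{for all but finitely many }p .
\end{equation}
Fix such an $x$ at which \eqref{eq:pansu} holds and which is not an endpoint of a shortcut. Let $y\to x$ and put $t=2d(x,y)$. We must show that
\[
 f(y)-f(x)-\langle\nabla f(x),\pi(y)-\pi(x)\rangle=o(t).
\]
If $\rho(x,y)\le5t$, this follows from \eqref{eq:pansu}.

Otherwise, let $\{a,b\}=\{p,p'\}$ be the shortcut given by Lemma~\ref{lem:one}, and let $w=yb^{-1}a$. The element $b^{-1}a=z_n^{\pm1}$ is central. Hence $\pi(w)=\pi(y)$ and $\rho(a,w)=\rho(b,y)\le5t<5r_n$. Consequently
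\[
 \rho(x,w)\le10t,\qquad\norm{f(y)-f(w)}\le\beta_p .
\]
As $t\to0$, the point $p$ leaves every finite set, because $\rho(x,a)\le5t$ and $x$ is not an endpoint. So $\beta_p=o(t)$ by \eqref{eq:bc}. Applying \eqref{eq:pansu} to $w$ finishes the proof.
\end{proof}

\section{Summability of the vertical increments}\label{sec:sum}

We now verify the hypothesis of Proposition~\ref{prop:crit} for the targets in items (4) and (5) of Theorem~\ref{thm:main}. We may assume that $f$ is $1$-Lipschitz for $\rho$. Let $g=\nabla f$, and let $g_n$ be the conditional expectation of $g$ with respect to $\Pc_n$. Each $g_n$ takes finitely many values, and all its components have norm at most $1$.

Call $p\in\Nc_n$ \emph{large} if $\beta_p\ge4\cdot2^{-n}r_n$. Since $\#\Nc_n\le Cr_n^{-Q}$, the other points contribute at most $C\sum_n2^{-nQ}$ to the sum. It remains to treat the large points.

Let $p\in\Nc_n$ be large and put $t=\beta_p/4$, so that $t\in[2^{-n}r_n,r_n]$. Let $w$ attain the maximum that defines $\beta_p$, and put
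\[
 v_p=\int\big(f(wxz_n)-f(wx)\big)\phi_t(x)\,dx .
\]
The map $x\mapsto f(xz_n)-f(x)$ is $2$-Lipschitz because $z_n$ is central. Hence
\begin{equation}\label{eq:vp}
 \norm{v_p}\ge\beta_p-2t=2t .
\end{equation}
For admissible $H$ write $K_H(x)=K_{H,t,r_n}(w^{-1}x)$. This map is supported in $B_p$, and by Lemma~\ref{lem:kernel}
\begin{equation}\label{eq:rep}
 v_p=\int_{B_p}\langle g,K_H\rangle\,d\mu .
\end{equation}

\subsection{Uniformly convex targets}

\begin{proof}[Proof of Theorem~\ref{thm:main}(4)]
Uniformly convex spaces have the RNP. We equip $Y^h$ with the sum of the norms and take $H=V_1$.

The map $g-g_{n+1}$ has norm at most $2h$, and it has mean zero on each cell of $\Pc_{n+1}$. By condition (b), replacing $g$ with $g_{n+1}$ in \eqref{eq:rep} changes the integral by at most $2^{-n}r_n\le t$.

Applying Lemma~\ref{lem:kernel}(1) to the coordinates of $\pi$ shows that $\int K_H\,d\mu=0$. Since $g_n$ is constant on $B_p$, we may also subtract $g_n$. By \eqref{eq:vp}, H\"older's inequality and Lemma~\ref{lem:kernel}(2), which applies because $q<Q$,
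\[
 t\le\Big\Vert\int_{B_p}\langle g_{n+1}-g_n,K_H\rangle\,d\mu\Big\Vert
 \le Ct^{1-Q/q}\Big(\int_{B_p}\norm{g_{n+1}-g_n}^q\,d\mu\Big)^{1/q}.
\]
Thus $\beta_p^Q\le C\int_{B_p}\norm{g_{n+1}-g_n}^q\,d\mu$. The balls $B_p$ of each level are disjoint, so
\[
 \sum_{p\text{ large}}\beta_p^Q\le C\sum_n\int_X\norm{g_{n+1}-g_n}^q\,d\mu
 \le C\sup_n\int_X\norm{g_n}^q\,d\mu<\infty .
\]
The second inequality is Pisier's martingale inequality for $q$-uniformly convex spaces \cite{Pis}, applied to each component.
\end{proof}

\subsection{Banach lattices}

\begin{proof}[Proof of Theorem~\ref{thm:main}(5)]
Let $\G=\Hb^m$. We may assume that $2\le q<m+1=Q/2$. Renorming at the outset, we may also assume that $Y$ is a subspace of a lattice $E$ that is $q$-concave with constant $1$. Replace $E$ with the closed sublattice generated by $f(X)$. This sublattice is separable, so we may represent it as an ideal in $L_1(\Sigma)$.

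For $G\in E^h$, let $|G|=(\sum_iG_i^2)^{1/2}\in E$ be the pointwise Euclidean length. Put
\[
 \mathcal E_n(I)=\int_I\big\Vert\,|g_n|\,\big\Vert^q\,d\mu .
\]
We have $\mathcal E_n(X)\le h^q\mu(X)$ for all $n$. It therefore suffices to prove that, for every $I\in\Pc_n$,
\begin{equation}\label{eq:goal}
 \sum_{\substack{p\in\Nc_n\cap I\\ p\text{ large}}}\beta_p^Q\le C\big(\mathcal E_{n+1}(I)-\mathcal E_n(I)\big).
\end{equation}
Indeed, the right-hand sides telescope when summed over $I$ and $n$.

Let $G\in E^h$ be the value of $g_n$ on $I$, and let $\varepsilon\in(0,1)$. Choose a measurable map $e$ from $\Sigma$ to the unit sphere of $\R^h$, with finitely many values $e_1,\dots,e_l$, such that
\[
 \langle G,e\rangle\ge(1-\varepsilon)|G|\qquad\text{pointwise on }\Sigma .
\]
For $x\in I$ decompose, pointwise on $\Sigma$,
\[
 g_{n+1}(x)=a(x)e+b(x),\qquad a(x)=\langle g_{n+1}(x),e\rangle,\qquad b(x)\perp e .
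\]
Since $q\ge2$, we have $(|a|^q+|b|^q)^{1/q}\le|g_{n+1}|$ pointwise. By $q$-concavity,
\[
 \norm{a(x)}^q+\big\Vert\,|b(x)|\,\big\Vert^q\le\big\Vert\,|g_{n+1}(x)|\,\big\Vert^q .
\]
The mean of $a$ over $I$ is $\langle G,e\rangle$. Integrating over $I$ and applying Jensen's inequality, we obtain
\begin{equation}\label{eq:b}
 \int_I\big\Vert\,|b|\,\big\Vert^q\,d\mu\le\mathcal E_{n+1}(I)-(1-\varepsilon)^q\mathcal E_n(I).
\end{equation}

We next bound the vertical increments by $b$ alone. Let $P_k$ be multiplication by the indicator of $\{e=e_k\}$, and let $H_k=e_k^\perp$. These hyperplanes are admissible because $m\ge2$. Let $p\in\Nc_n\cap I$ be large. Apply $P_k$ to \eqref{eq:rep} with $H=H_k$ and sum over $k$. This gives
\[
 v_p=\int_{B_p}\sum_kP_k\langle g,K_{H_k}\rangle\,d\mu .
\]

The sets $\{e=e_k\}$ are disjoint. Hence for all $G'\in E^h$ and $y_1,\dots,y_l\in\R^h$,
\begin{equation}\label{eq:disj}
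 \Big|\sum_kP_k\langle G',y_k\rangle\Big|\le|G'|\max_k|y_k| .
\end{equation}
On each cell of $\Pc_{n+1}$ we may subtract a constant from each $K_{H_k}$ without changing its pairing with $g-g_{n+1}$. So \eqref{eq:disj} and condition (b) show that replacing $g$ with $g_{n+1}$ changes the integral by at most $2^{-n}r_n\le t$.

Since $K_{H_k}$ is orthogonal to $e_k$, we have $P_k\langle g_{n+1},K_{H_k}\rangle=P_k\langle b,K_{H_k}\rangle$. All the $K_{H_k}$ have the same majorant. Using \eqref{eq:vp}, \eqref{eq:disj} and Lemma~\ref{lem:kernel}(2), now with $\kappa=Q-1$ and $q<Q/2$, we get
\[
 t\le\int_{B_p}\big\Vert\,|b(x)|\,\big\Vert\,K^*(w^{-1}x)\,dx
 \le Ct^{1-Q/q}\Big(\int_{B_p}\big\Vert\,|b|\,\big\Vert^q\,d\mu\Big)^{1/q}.
\]
Therefore $\beta_p^Q\le C\int_{B_p}\Vert\,|b|\,\Vert^q\,d\mu$. The balls $B_p$ are disjoint subsets of $I$. Summing over $p$, using \eqref{eq:b} and letting $\varepsilon\to0$ proves \eqref{eq:goal}.
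\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:l1}]
The space $\ell_1$ is a $1$-concave lattice with the RNP. Apply Theorem~\ref{thm:main} to $\Hb^2$, for which $Q=6$.
\end{proof}

\section{Targets without finite cotype}\label{sec:cotype}

In this final section we prove Theorem~\ref{thm:cotype}. Here $(X,d,\mu)$ is an arbitrary $Y$-LDS, and hence also an $\R$-LDS. We use four known facts. The first three can be found, with their original sources, in \cite[Section 2.2]{BW}.
\begin{enumerate}
\item[(F1)] If $U\subseteq X$ is measurable, then for almost every $x\in U$ we have $\dist(y,U)=o(d(x,y))$ as $y\to x$.
\item[(F2)] Every compact subset of positive measure is a $Y$-LDS with the same charts.
\item[(F3)] If maps $f_j\colon X\to Y$ are uniformly Lipschitz and converge pointwise to $f$, then
\[
 \norm{\Lip(f;\cdot)}_{L_\infty}\le\liminf_j\norm{\Lip(f_j;\cdot)}_{L_\infty}.
\]
\item[(F4)] Let $(U,\varphi\colon X\to\R^n)$ be a chart, and let $f$ be a Lipschitz map from $X$ into a space with the RNP. Through almost every $x\in U$ there are $n$ Lipschitz curve fragments along which $f$ and $\varphi$ are differentiable at $x$, and for which the $n$ derivatives of $\varphi$ form a basis of $\R^n$.
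\end{enumerate}
Fact (F4) follows from Bate's theorem \cite{Bat} that, after a countable decomposition, $\mu|_U$ has $n$ Alberti representations that are independent with respect to $\varphi$. By the RNP, $f$ is differentiable almost everywhere along each of their fragments.

\subsection{Adding functions on separated scales}

Write $Mu(x)=\sup_{y\ne x}\norm{u(y)-u(x)}/d(x,y)$. The proof of the next lemma adds up functions that oscillate on different scales, as in the constructions of non-differentiable functions in \cite{Bat,BL}.

\begin{lemma}\label{lem:glue}
Let $X$ be a compact $Y$-LDS, and let $u_j\colon X\to Y$ be uniformly Lipschitz. If $u_j\to0$ uniformly and $\Lip(u_j;\cdot)\to0$ in measure, then $Mu_j\to0$ in measure.
\end{lemma}

\begin{proof}
Suppose not. After rescaling and passing to a subsequence, the $u_j$ are $1$-Lipschitz and $\mu(\{Mu_j>\varepsilon\})>\varepsilon$ for some $\varepsilon>0$ and all $j$.

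We select a further subsequence, radii $s_j\downarrow0$, and sets $G_j$ with $\mu(X\setminus G_j)<2^{-j-2}\varepsilon$, such that for all $x\in G_j$ and $y\in X$
\begin{equation}\label{eq:window}
 \norm{u_j(y)-u_j(x)}\le2^{-j}d(x,y)\quad\text{unless }s_{j+1}<d(x,y)<s_j .
\end{equation}
To do so, start with $s_1=1$. Given $s_j$, take $u_j$ so far along the sequence that $\sup\norm{u_j}\le2^{-j-1}s_j$ and that $\Lip(u_j;\cdot)<2^{-j}$ outside a set of measure less than $2^{-j-3}\varepsilon$. Then take $s_{j+1}\le s_j/2$ small enough.

Let $X'\subseteq\bigcap_jG_j$ be compact with $\mu(X\setminus X')<\varepsilon/2$. Fix $J$ with $2^{2-J}<\varepsilon$, and put $u=\sum_{j\ge J}u_j$. A given distance lies in at most one of the intervals $(s_{j+1},s_j)$. Hence $u$ and its partial sums satisfy
\begin{equation}\label{eq:ptw}
 \norm{u(y)-u(x)}\le2d(x,y)\qquad(x\in X',\ y\in X).
\end{equation}

The partial sums have pointwise Lipschitz constant at most $2^{1-J}$ on $X'$. By (F2) and (F3), $\Lip(u|_{X'};x)\le2^{1-J}$ for almost every $x\in X'$. By (F1) and \eqref{eq:ptw}, the same bound holds for $\Lip(u;x)$.

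On the other hand, the points $x\in X'$ with $Mu_j(x)>\varepsilon$ for infinitely many $j$ form a set of measure at least $\varepsilon/2$. For such $x$ and $j\ge J$, choose $y$ with $\norm{u_j(y)-u_j(x)}>\varepsilon d(x,y)$. By \eqref{eq:window}, $s_{j+1}<d(x,y)<s_j$, and the other terms of $u$ contribute at most $2^{1-J}d(x,y)$. So $\Lip(u;x)\ge\varepsilon-2^{1-J}>2^{1-J}$, a contradiction.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:cotype} and~\ref{thm:lattice}}

\begin{proof}[Proof of Theorem~\ref{thm:cotype}]
By \cite{BL,EB}, it suffices to show that every $1$-Lipschitz map $f$ from $X$ into a space $Z$ with the RNP is differentiable almost everywhere. By (F1) and (F2), we may assume that $X$ is compact and is covered by one chart $\varphi\colon X\to\R^n$. We may then also assume that $Z$ is separable.

Take finite-dimensional subspaces $\{0\}=Z_0\subseteq Z_1\subseteq\cdots$ with dense union in $Z$. For each $j$ take a countable set $\Xi_j$ of functionals of norm at most $1$ that vanish on $Z_j$ and satisfy
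\[
 \sup_{\xi\in\Xi_j}|\xi(v)|=\dist(v,Z_j)\qquad(v\in Z).
\]

At almost every $x$, the conclusion of (F4) holds and all the functions $\xi\circ f$ with $\xi\in\bigcup_j\Xi_j$ are differentiable. Let $D_x\colon\R^n\to Z$ be the linear map that sends the $n$ derivatives of $\varphi$ in (F4) to the corresponding derivatives of $f$. Then the differential of $\xi\circ f$ at $x$ is $\xi\circ D_x$. Since $D_x$ has finite rank,
\begin{equation}\label{eq:small}
 \sup_{\xi\in\Xi_j}\Lip(\xi\circ f;x)\le\Lip(\varphi;x)\sup_{|w|\le1}\dist(D_xw,Z_j)\longrightarrow0
\end{equation}
as $j\to\infty$.

Consider the decreasing sequence of functions
\[
 M_j(x)=\sup_{y\ne x}\frac{\dist(f(y)-f(x),Z_j)}{d(x,y)} .
\]
Choose a finite set $\Xi_j'\subseteq\Xi_j$ such that the map
\[
 u_j=(\xi\circ f)_{\xi\in\Xi_j'}\colon X\to\ell_\infty(\Xi_j')
\]
satisfies $Mu_j\ge M_j-1/j$ outside a set of measure $1/j$. The maps $u_j$ are $1$-Lipschitz. They tend to $0$ uniformly because $f(X)$ is compact. By \eqref{eq:small}, $\Lip(u_j;\cdot)\to0$ almost everywhere.

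Since $Y$ does not have finite cotype, the Maurey--Pisier theorem \cite{MP} gives linear maps $T_j\colon\ell_\infty(\Xi_j')\to Y$ with $\norm v\le\norm{T_jv}\le2\norm v$. Lemma~\ref{lem:glue}, applied to $T_j\circ u_j$, shows that $M_j\to0$ in measure. By monotonicity, $M_j\to0$ almost everywhere.

At a point $x$ where $M_j(x)\to0$, the difference quotients of $f$ form a relatively compact set. So do the vectors
\[
 \frac{f(y)-f(x)-D_x(\varphi(y)-\varphi(x))}{d(x,y)} .
\]
Any limit of these vectors as $y\to x$ is annihilated by every $\xi\in\Xi_0$, and is therefore zero. Hence $f$ is differentiable at $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
If $Y$ has finite cotype, it is $q$-concave for some $q<\infty$, and Theorem~\ref{thm:main} applies to $\Hb^m$ for any $m\ge\max(2,q)$. If $Y$ does not have finite cotype, then by Theorem~\ref{thm:cotype} every $Y$-LDS has PI pieces.
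\end{proof}

\end{document}
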